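# Polylogarithmic operator entanglement from root-of-unity representations of $U_q(\mathfrak{sl}_2)$ in XXZ spin-1/2 chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that local operators remain weakly entangled under the dynamics of the interacting XXZ spin-1/2 chain with $\Delta=\pm\cos(\pi/m)$, $m\ge3$. Across any bond, the operator at time $t$ is within $\varepsilon$, in operator norm, of a sum of $\exp(\mathrm{polylog}(t/\varepsilon))$ product operators. Its operator entanglement therefore grows at most polylogarithmically, and infinite-temperature correlation functions can be computed classically in quasi-polynomial time. The proof writes the creation operators of Bethe strings as open-ended transfer operators.

## 1. Introduction

This paper concerns the evolution $O(t)=e^{iHt}Oe^{-iHt}$ of local observables in the anisotropic Heisenberg chain. Quasilocal charges from root-of-unity representations [1], including the semicyclic charges of Zadnik, Medenjak and Prosen [2], give access to the conserved part of such an observable. Prosen and Žnidarič [3] asked whether integrability makes the whole operator $O(t)$ efficiently representable. The usual conjecture for the XXZ chain is that its operator entanglement grows logarithmically, whereas chaotic chains show linear growth.

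Logarithmic bounds are known for standard free-fermion chains [4,5] and for the Rule 54 automaton [6]. There are also results for special circuits [7,8]. Recent examples with $\sqrt t$ growth [9,10] show that solvability alone does not force a logarithm. For the interacting XXZ Hamiltonian the evidence is numerical and heuristic [6,11–13], and we know of no proven sublinear bound. Alba, Dubail and Medenjak [6] proposed constructing a sufficiently local map from this chain to a gas of quasiparticles, and left the construction open.

We construct such a map at $\Delta=\pm\cos(\pi/m)$ and obtain a polylogarithmic bound. The quasiparticles are the Takahashi–Suzuki strings [14]. Their Zamolodchikov–Faddeev operators are built in the spirit of [17], and we use their one-sided locality, an idea familiar from integrable field theory [18]. We show that they are matrix product operators with unitary auxiliary dynamics. The last two come from the representations underlying the charges of [1,2].

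The second section states the theorem and develops the string operators. In the third section we show that gluing two half-chains is a short sum of free-fermion maps, and deduce the theorem. Section 4 gives applications to entanglement and simulation.

## 2. The model and representations of $U_q(\mathfrak{sl}_2)$

### 2.1. Anisotropic Heisenberg model and operator Schmidt rank

On the infinite chain let
$$H=\sum_x\big(2\sigma_x^+\sigma_{x+1}^-+2\sigma_x^-\sigma_{x+1}^++\Delta(\sigma_x^z\sigma_{x+1}^z-1)\big).$$

**Definition.** Given a bond, $\mathrm{rk}_\varepsilon(X)$ is the least number of terms in a sum $\sum_iA_i\otimes B_i$ that is within $\varepsilon$ of $X$ in operator norm. Here $A_i$ and $B_i$ act on opposite sides of the bond.

**Theorem.** *Let $\Delta=\pm\cos(\pi/m)$ with integer $m\ge3$. Let $O$ act on $r$ consecutive sites, with $\|O\|\le1$. There is $C=C(m,r)$ such that, for every bond, every $t\in\mathbb R$ and $0<\varepsilon<1/2$,*
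$$\log \mathrm{rk}_\varepsilon(O(t))\le C\ell^{C},\qquad \ell=\log\frac{2+|t|}{\varepsilon}.$$

Conjugating every second spin by $\sigma^z$ turns $H(\Delta)$ into $-H(-\Delta)$. We may therefore take $\Delta=\cos\gamma$ with $\gamma=\pi/m$. Constants $C,c,\delta_0>0$ depend only on $m,r$ and may change between occurrences.

### 2.2. Bethe strings on the infinite chain

Let $\mathcal H$ be the Hilbert space spanned by configurations with finitely many down spins (magnons). Write $\operatorname{sh}=\sinh$, $[n]=\sin n\gamma/\sin\gamma$, and
$$e_k(u)=\frac{\operatorname{sh}(u+\frac{ik\gamma}2)}{\operatorname{sh}(u-\frac{ik\gamma}2)},\qquad f(u)=\frac{\operatorname{sh}(u+i\gamma)}{\operatorname{sh}u},\qquad z_x(u)=\frac{e_1(u)^x}{\operatorname{sh}(u-\frac{i\gamma}2)}.$$
For $x_1<\dots<x_N$ define
$$\Phi_x(u)=\sum_{\pi\in S_N}\prod_{a<b}f(u_{\pi a}-u_{\pi b})\prod_az_{x_a}(u_{\pi a}),\qquad \hat\psi(u)=\sum_x\psi(x)\Phi_x(u).$$
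By the Bethe ansatz, $H$ multiplies $\hat\psi$ by $\sum_a(2e_1(u_a)+2/e_1(u_a)-4\Delta)$, and the shift multiplies it by $\prod_ae_1(u_a)$.

There are $m$ types of strings. Type $n=1,\dots,m-1$ with real centre $\lambda$ consists of the points $\lambda+i(n+1-2j)\gamma/2$, $1\le j\le n$. Type $\circ$ consists of the point $i\pi/2-\lambda$. The letter $\lambda$ will include the type, and integrals will include sums over types. Put
$$F(\lambda,\mu)=\prod_{u\in\lambda,\,u'\in\mu}f(u-u'),\qquad w_n=\frac{\sin^{2n}\gamma}{2\pi\sin n\gamma},\qquad w_\circ=w_1.$$
Plancherel formulas of the following kind go back to [15]; see also [16]. We include a proof for our case.

**Lemma 1.** *The map $\psi\mapsto\hat\psi$ is unitary onto the symmetric functions of strings, with norm*
$$\|\psi\|^2=\sum_k\frac1{k!}\int\frac{|\hat\psi(\lambda_1,\dots,\lambda_k)|^2}{\prod_{i<j}|F(\lambda_i,\lambda_j)|^2}\prod_iw(\lambda_i)\,d\lambda_i .$$

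*Proof.* Let $\Phi^*$ be $\Phi$ with $\gamma$ replaced by $-\gamma$. On strings it equals $\overline\Phi$, up to one sign for each $\circ$. We use three regularity facts.

1. The poles at $u_a=u_b$ cancel. On a string only one ordering of its members survives, and the $z$'s telescope. Thus $\Phi$ and $\Phi^*$ are singular only when the top of a string is $-i\gamma/2$ or its bottom is $i\gamma/2$.
2. Both functions vanish if $m$ arguments are spaced by $i\gamma$, since then no ordering survives.
3. The zeros of $F$ lie at distance at least $\gamma$ from real centres, except for pairs of types $n$ and $\circ$. These have one zero, reached by raising the first argument by $(m-n-1)\gamma/2$. For $n=m-1$ it is compensated by fact 2.

We prove orthonormality of $\Phi_y,\Phi_x$ by induction on $N$, assuming by symmetry that $y_N\ge x_N$. With primes denoting removal of the last entry,
$$\Phi_y(u)=\sum_az_{y_N}(u_a)\prod_{b\ne a}f(u_b-u_a)\,\Phi_{y'}(u\setminus u_a).\tag{1}$$
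Only bottoms $u_a$ of strings contribute.

Fix strings $u'$ with $N-1$ magnons. Integrate $I(u)=z_{y_N}(u)\Phi_x^*(u',u)/\prod_bf(u-u_b')$ around the strip $-\pi/2\le\operatorname{Im}u\le0$. Its poles are $-i\gamma/2$ and the points lying $i\gamma$ below strings of length $l\le m-2$. The residue theorem gives
$$\delta_{x_Ny_N}\Phi^*_{x'}(u')=w_1\Big(\int_{\mathbb R}-\int_{\mathbb R-i\pi/2}\Big)I\,du+\sum_{\text{strings}}\sin\gamma\,\sin(l\gamma)\,I_l .$$
Here $I_l$ is $I$ at the pole, with that string's factors omitted from the denominator.

Multiply by $\Phi_{y'}(u')$ and integrate over $u'$. By induction the left side becomes $\delta_{xy}$. The line integrals give the terms of (1) in which $u_a$ is a string by itself.

In each residue term, raise the centre by $\gamma/2$ so that the lengthened string becomes real. The denominator contains $F(\mu,\text{old})F(\text{new},\mu)$ for every other string $\mu$, and facts 1–3 show that no singularity is met. For $l=1$, the final pole of $\Phi_{y'}$ is cancelled by $z_{y_N}$ because $y_N>y_{N-1}$. The integrands decay exponentially in each centre. Since $w_l\sin\gamma\sin l\gamma=[l+1]w_{l+1}$, we obtain exactly the remaining terms of (1).

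For surjectivity, the range is invariant under multiplication by $\prod_ae_1(u_a-w)^{\pm1}$, $w\in\mathbb R$, by (4) below. These functions separate almost all string configurations, so the range is $L^2$ of a measurable set. That set has full measure, because for every choice of types some analytic function $\Phi_x$ is not identically zero. ∎

Define the real antisymmetric phase $\theta$ by $e^{i\theta(\lambda,\mu)}=-F(\lambda,\mu)/F(\mu,\lambda)$. It is bounded and analytic in a strip around real centres. Multiplying $\hat\psi$ by $\prod_i\sqrt{w(\lambda_i)}\prod_{i<j}e^{i\theta(\lambda_i,\lambda_j)/2}/F(\lambda_i,\lambda_j)$ identifies $\mathcal H$ with the fermionic Fock space over $L^2(\mathbb R)^{\oplus m}$.

Let $c(\lambda)$ be its annihilation operators and $\mathcal N$ the number of strings. For configurations of strings put $\omega(u,u')=\sum_{\lambda\in u,\mu\in u'}\theta(\lambda,\mu)$. Regarding $u$ as a multiplication operator, define
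$$Z^L(\lambda)=e^{i\omega(u,\lambda)/2}c(\lambda),\qquad K(\lambda)=(-1)^{\mathcal N}e^{i\omega(u,\lambda)},\qquad Z^R=K^{-1}Z^L.\tag{2}$$
Thus $Z^L(\lambda)$ sends $\hat\psi$ to $\sqrt w\,\hat\psi(\lambda,u)/F(\lambda,u)$, and $Z^R$ has $F(u,\lambda)$ in the denominator. Reflection of the chain exchanges $Z^L(\lambda)$ and $Z^R(-\lambda)$, up to a sign.

For type $n$, each magnon $u$ contributes $e_n(u-\lambda-i\gamma/2)$ to $1/F(\lambda,u)$. It contributes $e_{n-1}(u-\lambda)e_{n+1}(u-\lambda)$ to $K$. Also $K_\circ(\lambda)=K_{m-1}(-\lambda)^{-1}$.

### 2.3. Lax operators and carriers

Let $S^z|j\rangle=(k/2-j)|j\rangle$, $S^-|j\rangle=|j+1\rangle$ and $S^+|j\rangle=[j][k-j+1]|j-1\rangle$, for $j\ge0$. In the site basis (empty, occupied), set
$$\mathbf L^{(k)}(w)=\frac1{\operatorname{sh}(w+\frac{i(k+1)\gamma}2)}\begin{pmatrix}\operatorname{sh}(w+i\gamma(\frac12+S^z))&\operatorname{sh}(i\gamma)S^-\\ \operatorname{sh}(i\gamma)S^+&\operatorname{sh}(w+i\gamma(\frac12-S^z))\end{pmatrix}.\tag{3}$$
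We think of the auxiliary space as a *carrier* holding $j$ magnons. Let $b_j$ be the diagonal entry of (3) for an empty site. Let $\mathbf T_J$ be the product of (3) over an interval $J$, with the leftmost site acting first.

For finitely supported $\psi$, the coefficientwise limit of $b_j^{-x-1}\langle j|\mathbf T_{\le x}(w)|0\rangle\psi$ as $x\to\infty$ has transform
$$\frac{\operatorname{sh}(i\gamma)^j}{[j]!}\,\hat\psi(S,u)\prod_a\frac{\operatorname{sh}(u_a-w+\frac{ik\gamma}2)}{\operatorname{sh}(u_a-w-\frac{ik\gamma}2+ij\gamma)},\qquad S=\{w+\tfrac{ik\gamma}2-il\gamma\}_{0\le l<j}.\tag{4}$$
For $k=1$ this is the standard action on Bethe covectors [19]. The unwanted terms vanish in the limit when the $u_a$ are near $-i\gamma/2$. For integer $k\ge j$ and generic $\gamma$ it follows by fusion [20], with the constant fixed on $j$ adjacent magnons. After the geometric tails are summed, both sides are rational in the exponentiated parameters. Hence (4) holds for all $k$ at $\gamma=\pi/m$, for $j<m$, and it holds on strings whenever the tails converge.

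For integer $0\le k\le m-1$, let $V_k$ be the quotient with basis $|0\rangle,\dots,|k\rangle$, rescaled so that $S^+=(S^-)^\dagger$. Direct calculation gives the following.

- *Unitarity.* $\mathbf L(w)\mathbf L(-w)=1$, and $\mathbf L(w)$ is unitary for real $w$.
- *Crossing.* Transposing the matrix in (3) in $V_k$ is equivalent, by a signed reversal of the basis, to changing its sign and replacing $w$ by $-w-i\gamma$.
- *Emptying.* $|b_j(w)|\le1-ce^{-2|\operatorname{Re}w|}$ for $j\ge1$ and $|\operatorname{Im}w|\le\delta_0$.

Let $W$ be a tensor product of such carriers, and let $\mathcal H_\mp$ describe the two sides of a bond. A carrier starting empty at $-\infty$ and ending empty at $+\infty$ defines
$$\mathbf T_-:\mathcal H_-\to\mathcal H_-\otimes W,\qquad \mathbf T_+:W\otimes\mathcal H_+\to\mathcal H_+,\qquad A=\mathbf T_+\mathbf T_- .$$
These maps are unitary for real parameters, because carriers moving in either direction empty out. They are analogous to the vertex operators of [23]. By geometric summation, they and their inverses are analytic for $|\operatorname{Im}w|\le\delta_0$ on each $N$-magnon sector. For bounded $N$ their norms are at most $Ce^{C|\operatorname{Re}w|}$.

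At real parameters, $W$ is irreducible under the four blocks of its Lax operator. Indeed, these blocks generate a $*$-algebra by unitarity, and emptying shows that every nonzero invariant subspace contains $|0\rangle$.

We will use uniqueness of minimal matrix product representations [22]. If an irreducible carrier and another carrier of the same dimension have the same elements $\langle0|\mathbf T_J|0\rangle$ on all finite chains, then they are similar, by a unique map fixing $|0\rangle$.

**Lemma 2.** *For $E\in\operatorname{End}W$, real $\operatorname{Re}w$ and $|\operatorname{Im}w|\le\delta_0$, the operators $\mathbf T_-(w)^{-1}E\,\mathbf T_-(w)$ and $\mathbf T_+(w)E\,\mathbf T_+(w)^{-1}$ have norm at most $2\|E\|$.*

*Proof.* Vacuum elements of carriers commute, also on inhomogeneous chains. Uniqueness therefore gives a rational matrix $\check R(w-v)$ on $W\otimes W$ that exchanges the parameters of two successive carriers. It is unitary on the real axis, and $\check R(0)=1$.

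Take $v=\operatorname{Re}w$. Using subscripts for the first and second carriers,
$$\mathbf T_1(w)^{-1}E_1\mathbf T_1(w)=\mathbf T_1(v)^{-1}\mathbf T_2(w)^{-1}\,\check R^{-1}E_1\check R\;\mathbf T_2(w)\mathbf T_1(v).$$
Let $\alpha<\infty$ be the best constant on sectors with at most $N$ magnons. Since $\mathbf T_1(v)$ is unitary and $\check R=1+O(\delta_0)$, we obtain $\alpha\le1+C\delta_0\alpha$. This gives $\alpha\le2$ for small $\delta_0$, independently of $N$. The second statement follows by reflection. ∎

### 2.4. String operators as matrix products

Put $X(\lambda)=Z^L(\lambda)$ for types $n\le m-1$, and $X(\lambda)=Z^L(-\lambda)^\dagger$ for type $\circ$.

**Lemma 3.** *Between finitely supported vectors,*
$$X(\lambda)=\sum_x\zeta(\lambda)^x\,\mathbf v_x(\lambda)\,\mathbf T_{<x}(\lambda)|0\rangle .\tag{5}$$
*The vertex $\mathbf v_x:\mathbb C^2\otimes W\to\mathbb C^2$ acts at site $x$. It is rational in $e^\lambda$, with no poles at real $\lambda$. The data are:*

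- *for $n\le m-2$: $W=V_{n-1}\otimes V_{n+1}$ and $\zeta=e_n$;*
- *for $m-1$ and $\circ$: $W=V_{m-2}$ and $\zeta=\pm e_{m-1}$, with the Lax operator multiplied by $\sigma^z$.*

*The corresponding operator $A(\lambda)$ equals $K(\lambda)$, or $K(-\lambda)^{-1}$ for type $\circ$.*

*Proof.* Let $n\le m-2$. By (4), $Z^L$ is a constant times the following product. First apply the element $j=n$ of $V_n$ at $\lambda-i\gamma/2$, then the element $j=0$ of $V_n$ at $\lambda+i\gamma/2$. The tails of the second factor converge because $n\le m-2$.

By crossing and unitarity, $V_n\otimes V_n$ contains a singlet vector on which this double Lax operator is the scalar $1/e_n(\lambda)$. The quotient by this vector has dimension $n(n+2)$. Its vacuum elements equal those of $V_{n-1}\otimes V_{n+1}$ at $\lambda$, since fusion writes both as the same product of spin-1/2 vacuum elements. Uniqueness identifies the quotient with $W$, by a rational map regular at real $\lambda$. This is the fusion relation of [21].

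The double carrier is thus triangular: it starts in $W$ and may fall into the singlet, where it stays. Paths that never fall vanish in the limit, by emptying. Summing over the site of the fall gives (5).

For type $m-1$, use (4) with $k=m-2$, $j=m-1$, $w=\lambda$. The product in (4) is $1/F(\lambda,u)$ times the magnon parity. The state $|m-1\rangle$ cannot emit, and paths above it cannot return because $[m]=0$. On this state $\mathbf L=\sigma^z/e_{m-1}$. Summing over the site where it is entered gives (5).

For type $\circ$, use $k=0$, $j=1$, $w=i\pi/2-\lambda$, which gives $Z^R(\lambda)$. The carrier absorbs a magnon and then remains among $|1\rangle,\dots,|m-1\rangle$. On this block, $\mathbf L/b_1$ is $\sigma^z\mathbf L^{(m-2)}(-\lambda)$ up to a diagonal change of basis. Reflection and the adjoint give (5). The last assertion follows from (4) with $j=0$. ∎

**Example.** For $m=3$, which covers $\Delta=\pm1/2$, the three carriers are $V_2,V_1,V_1$. In general, the block $|1\rangle,\dots,|m-1\rangle$ used for type $\circ$ is the block that appears between the two end spins of the semicyclic densities of [2].

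We need bounds away from the real axis. First,
$$\|\zeta(w)^{|J|}\mathbf T_J(w)\|\le\dim W,\qquad -\gamma\le\operatorname{Im}w\le0.\tag{6}$$
On the real axis this operator is unitary. At $w=\lambda-i\gamma$, crossing makes each $V_k$ factor a partially transposed unitary, times
$$\big|\operatorname{sh}(\lambda+\tfrac{i(k+1)\gamma}2)/\operatorname{sh}(\lambda+\tfrac{i(k-1)\gamma}2)\big|$$
per site. These scalars cancel $|\zeta|$ in every case. The only possible pole, at $w=-i\gamma$ for $k=1$, is cancelled by $\zeta=\pm e_2$. The three-lines theorem proves (6).

Second, counting configurations gives $\|\mathbf T_J(w)\|\le(C+C|J|)^{C(N+1)}$ on $N$ magnons, for $|\operatorname{Im}w|\le\delta_0$. Third, $|\zeta(w)|\le\exp(-c|\operatorname{Im}w|e^{-2|\operatorname{Re}w|})$ in the lower half of that strip.

Consider $X_+=\sum_{x\ge1}\zeta^x\mathbf v_x\mathbf T_{[1,x)}$. Use (6) for the initial terms and the other two bounds for the tail. For $-\delta_0\le\operatorname{Im}w<0$, we get
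$$\|X_+(w)\|\le C\big((N+1)e^{|\operatorname{Re}w|}/|\operatorname{Im}w|\big)^C.\tag{7}$$

### 2.5. The problem of cutting the chain

For a spin configuration $\nu$ on sites $1,\dots,r$, define the gluing map
$$M_\nu:\mathcal H\otimes\mathcal H\to\mathcal H,\qquad M_\nu(\psi\otimes\psi')=R_-\psi\otimes|\nu\rangle\otimes R_+\psi' .$$
Here $R_-$ contracts the sites $x>0$ with the empty state, and $R_+$ does the same for $x\le r$. We also allow an empty middle interval, and then write $M_\emptyset$.

**Lemma 4.** *Each $M=M_\nu$ satisfies*
$$\begin{aligned}Z^LM-M(Z^L\otimes1)&=B_1\,(K\otimes1),\\ Z^{L\dagger}M-M(Z^{L\dagger}\otimes1)&=B_2\,(K^{-1}\otimes1),\\ M(Z^{R\dagger}\otimes1)&=B_3,\end{aligned}\tag{8}$$
*and the reflected identities. Here $B_1,B_3$ are distributional boundary values of functions analytic below the real axis, and $B_2$ of one analytic above it. All obey (7). Moreover,*
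$$\|A(w)M(A(w)^{-1}\otimes A(w)^{-1})\|\le Ce^{C|\operatorname{Re}w|},\qquad|\operatorname{Im}w|\le\delta_0.\tag{9}$$

*Proof.* Split (5) as $X=X_-+X_+\mathbf T_-$. The part $X_-$ commutes with gluing. Use a prime for the discarded right half of the first copy. Then
$$XM-M(X\otimes1)=X_+\mathbf T_-M-M(X_+'\mathbf T_-\otimes1).$$
Substitute $\mathbf T_-=\mathbf T_+'^{-1}A$. Since the discarded half ends empty, $\mathbf T_+'^{-1}$ and $X'_+$ act here only on bounded magnon numbers. Together with (7), this gives the form $B(A\otimes1)$, with $B$ analytic below the axis.

For $X^\dagger$, insert $AA^{-1}$ on the first copy and use $R_-A=\langle0|\mathbf T_-R_-$. The two terms multiplying $A^{-1}$ become
$$\mathbf T_-^{-1}\big(X_+^\dagger\langle0|\big)\mathbf T_-M,\qquad \mathbf T_-^{-1}\big(R_-X_+'^\dagger\mathbf T'_+\big)\mathbf T_- ,$$
where the second is glued to the untouched right factor. Expand the brackets in matrix units on $W$. Lemma 2 and (7) bound their continuations above the axis. This proves the first two identities; for type $\circ$ their roles are exchanged.

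For the third, use the reflection of (5). Its terms with $x>0$ drop out. For types $n$ the vertex has no magnon to remove, and for type $\circ$ it creates a magnon that $R_-$ kills. The remaining sum is bounded by the reflection of (7). All these identities can be checked between finitely supported vectors, where the matrix elements are analytic across the axis.

Finally, $\mathbf T_-R_-A^{-1}=R_-\mathbf T_+'^{-1}$ involves only bounded magnon numbers in the carrier and the discarded half. Also $R_+A^{-1}=\langle0|\mathbf T_+^{-1}R_+$. Lemma 2 now gives (9). ∎

## 3. Low-rank decomposition

### 3.1. Cutoffs

Call a quantity *polynomial*, *moderate* or *quasi-polynomial* if it is at most $e^{C\ell}$, $\ell^C$ or $\exp(\ell^C)$, respectively.

An error is *negligible* if it can be made smaller than $\exp(-\ell^\kappa)$ for any prescribed $\kappa$. The exponents produced by such an approximation may depend on $\kappa$. We make finitely many of these approximations in succession, choosing each $\kappa$ larger than the exponents already present. The approximations in this subsection have error $O(\varepsilon)$ and are made once, before any long sums appear.

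By the Lieb–Robinson bound [24], we may assume that $\ell$ is large and that $O(t)$ is approximately supported within distance $n=O(|t|+\ell)$ of the bond $(0,1)$. Put $O$ on sites $1,\dots,r$, and let $U$ be the time evolution combined with the required shift. It suffices to approximate
$$\sum_{\nu,\nu'}O_{\nu\nu'}\,M_\emptyset^\dagger U^\dagger M_\nu M_{\nu'}^\dagger UM_\emptyset\tag{10}$$
on vectors supported in that window.

On $N$ magnons, $H$ has norm $O(N)$ and moves one magnon by one site. Taylor expansion therefore confines all intermediate vectors, up to $\varepsilon$, to $[-n_0,n_0]$ with $n_0=O(n^2)$.

Write $\Gamma$ and $d\Gamma$ for multiplicative and additive second quantization, and $y=i\partial_\lambda$. Choose cutoffs with values in $[0,1]$ and $k$-th derivatives bounded by $C^k k!^2$:

- $\chi=1$ on $[-\Lambda,\Lambda]$, with support in $[-2\Lambda,2\Lambda]$;
- $\chi_1=1$ on $[-4\Lambda,4\Lambda]$, with support in $[-5\Lambda,5\Lambda]$.

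Put $I=[-6\Lambda,6\Lambda]$ and $Q=\chi\,1_{|y|\le Y}\,\chi$.

**Lemma 5.** *Take $\Lambda=C_1\ell$ and then $Y=e^{C_2\ell}$, with large $C_1,C_2$. Every unit vector supported in $[-n_0,n_0]$ satisfies $\|(1-\Gamma(Q))\psi\|\le\varepsilon$.*

*Proof.* For $|\lambda|\ge C\log n_0$ we have $\|c(\lambda)\psi\|\le Cn_0e^{-|\lambda|}$. For the last two types, the formulas in the proof of Lemma 3 absorb a magnon inside the window, with amplitude $O(e^{-|\lambda|})$.

For the other types use the product of two carriers. On the window, each differs from a diagonal unitary by $O(n_0e^{-|\lambda|})$, so the first gives the stated factor. The tail of the second is $O(1)$, because squared emission amplitudes are $O(e^{-2|\lambda|})$ and $1-|b_j|^2\ge ce^{-2|\lambda|}$.

Use (5) for types $n$, and the formula for $Z^R$ for type $\circ$. On $\psi$ they are analytic for $|\operatorname{Im}w|\le1/n_0$, with norm at most $(n_0e^{|\operatorname{Re}w|})^C$. Cauchy's estimate and (2) give the same type of bound for $\partial_\lambda c(\lambda)\psi$. Therefore
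$$\|(1-\Gamma(Q))\psi\|^2\le\langle\psi,d\Gamma(1-Q)\psi\rangle\le n_0^Ce^{-\Lambda}+(n_0e^\Lambda)^CY^{-2}.\qquad∎$$

We may now insert $\Gamma(Q)$ on both sides of every gluing map in (10), and restrict all centres to $I$. Auxiliary estimates will use at most $n_1=C\Lambda Y$ magnons. Put $\delta=1/\ell$.

Let $\tau(\lambda)\in\mathbb R^d$ list the Chebyshev polynomials in $\lambda/(8\Lambda)$ up to degree $C\ell^2$, separately for each type. Thus $d$ is moderate. Truncating the double Chebyshev series of $\theta$ gives
$$\tilde\theta(\lambda,\mu)=\tau(\lambda)^T\Omega\,\tau(\mu),$$
with $\Omega$ antisymmetric and with bounded entries. The omitted terms have absolute sum at most $\varepsilon/n_1^3$, also for $|\operatorname{Re}\lambda|\le7\Lambda$, $|\operatorname{Im}\lambda|\le\delta$.

Likewise, replace $U$ by $\Gamma(e^{i\xi_0})$, where $\xi_0=\eta_0\cdot\tau$ has coefficients $O(n)$. Define the *charges* $\Sigma=d\Gamma(\tau)$, and put $\beta_a(\lambda)=\frac12a^T\Omega\tau(\lambda)$. A real phase $\eta\cdot\tau$ is *slow* if its derivative is moderate on $I$. By Bernstein's inequality, its derivative is then moderate within distance $\delta$ of $\operatorname{supp}\chi_1$.

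### 3.2. Free-fermion estimates

Write $T\equiv T'$ if these one-particle operators differ by an operator of moderate rank and a negligible error. Let $P^\pm=1_{\pm y>0}$ and $P_\xi^\pm=e^{i\xi}P^\pm e^{-i\xi}$.

We use the following Fourier estimate. Let $\varkappa$ be a cutoff on an interval $J$, with derivatives bounded by $(C/h)^kk!^2$. Let $R$ be analytic in the strip of height $h$ below $J$, with $\|R(w)\|\le B(h/|\operatorname{Im}w|)^C$. Then
$$\Big\|\int\varkappa R\,e^{-iy\lambda}d\lambda\Big\|\le CB|J|\,e^{-c\sqrt{hy}},\qquad hy\ge1.\tag{11}$$
To see this, extend $\varkappa$ by its Taylor polynomial of order $k\simeq\sqrt{hy}$ and apply Stokes' formula down to depth $h/(Ck)$. The reflected estimate holds above $J$.

The next lemma is a quantitative form of the logarithmic transition in time–frequency limiting [25].

**Lemma 6.** *Let $\varkappa$ be $\chi$ or $\chi_1$, and let $\xi,\xi'$ be real polynomials of moderate degree and polynomial size on $I$.*

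*(a) $[P_\xi^\pm,\varkappa h]\equiv0$ if $h$ is bounded and analytic in a neighbourhood of $\operatorname{supp}\varkappa$ of inverse moderate width. This includes $h=e^{i\beta}$ for slow $\beta$.*

*(b) $\varkappa[P_\xi^-,P_{\xi'}^-]\equiv0$.*

*Proof.* Suppose a bounded function $g$ is supported in $J$ and its Fourier transform is negligible for $y>R/|J|$, with $R$ moderate. Then $P^+gP^-$ factors, up to a negligible error, through $1_J1_{|y|\le R/|J|}$. Taylor expansion of $e^{iy\lambda}$ gives this operator moderate approximate rank. With (11), this proves (a).

For (b), take $\xi'=0$. Let $\varrho(\lambda)$ be the distance to the complex zeros of $\partial_\lambda\xi$, truncated above at $1$ and below at a sufficiently small inverse polynomial. Cover $\operatorname{supp}\varkappa$ by intervals of length comparable to $c\varrho/\deg\xi$. Their number is moderate. Split $\varkappa=\sum_J\varkappa_J$ into cutoffs adapted to them.

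On a disc around $J$, either $|\partial_\lambda\xi||J|\le C$, or $\partial_\lambda\xi$ varies by a small relative amount. In both cases $e^{i\xi}$ is bounded on at least one half-disc. Thus one of $P^\pm\varkappa_Je^{i\xi}P^\mp$ is $\equiv0$. Also $[P^\pm,\varkappa_J]\equiv0$. Finally,
$$P^+e^{i\xi}P^-e^{-i\xi}P^-=-P^+e^{i\xi}P^+e^{-i\xi}P^-.$$
After multiplication by $\varkappa_J$, one of these two expressions is therefore $\equiv0$. The commutator is this operator minus its adjoint. Sum over $J$. ∎

Call a product of cutoffs, projections $P_\xi^\pm$ and slow phases *regular* if it contains a cutoff. Use the same word for sums of boundedly many such products. Regular operators commute modulo $\equiv$, and conjugation by $e^{i\xi}$ preserves regularity. The operator $Q$ is regular, since linear phases are allowed in $P_\xi^\pm$.

For a contraction $T$, let $\mathcal G(T)$ consist of sums of operators
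$$c^\dagger(f_1)\cdots c^\dagger(f_j)\,\Gamma(T)\,c(g_1)\cdots c(g_k).$$
The vectors have norm at most one, $j,k$ are moderate, and the number of terms and their coefficients are quasi-polynomial. Normal ordering gives $\mathcal G(T)\mathcal G(T')\subset\mathcal G(TT')$. Moreover,
$$\Gamma(T+|f\rangle\langle g|)=\Gamma(T)+c^\dagger(f)\Gamma(T)c(g).$$
Consequently, on sectors with polynomially many particles:

- **(G1)** If $T\equiv T'$, then $\mathcal G(T)$ and $\mathcal G(T')$ agree up to negligible errors.
- **(G2)** If $\varphi$ is bounded, $X\in\mathcal G(T)$ and $S\equiv e^\varphi Te^{-\varphi}$, then $\|e^{d\Gamma(\varphi)}Xe^{-d\Gamma(\varphi)}\|$ is at most a quasi-polynomial times $\|\Gamma(S)\|$.

Apply (G2) to the components of $\pm\tau$. It shows that $\Gamma(Q)$ changes $\Sigma$ by only a moderate amount, up to exponentially decaying tails.

### 3.3. Gaussian form of the gluing map

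Let $u$ be the output configuration of $M$, and $u_L,u_R$ its input configurations. Their charges are $\Sigma,\Sigma_L,\Sigma_R$. Put $\Xi=\Sigma-\Sigma_L-\Sigma_R$.

For a function $h(u,u_L,u_R)$, write $h\circ M$ for multiplication of the kernel by $h$. If $h$ is an integral of products of functions of the three arguments, its multiplier norm is at most the integral of the products of their suprema. By Fourier series, $e^{i\Sigma^T\Omega\Sigma_L}$ and the analogous functions have quasi-polynomial multiplier norm on our sectors.

Define
$$q=\tfrac12\big(\omega(u,u_L)-\omega(u,u_R)+\omega(u_L,u_R)\big),$$
and define $\tilde q$ in the same way using $\tilde\theta$. Expanding the exponential shows that $M'=e^{i(q-\tilde q)}\circ M$ is within $O(\varepsilon)$ of $M$. We use $M'$ in (10) from now on.

With $G(x)=e^{-|x|^2}$, put
$$\widetilde M_g=[e^{iq}G(\Xi-g)]\circ M,\qquad g\in\mathbb R^d.$$
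In (9), conjugation by $A(w)$ multiplies the kernel by $e^{\pm i\omega(u-u_L-u_R,\pm w)}$, up to parity. Completing the square in $G$, and using both $w$ and $\bar w$, bounds $\|\widetilde M_g\|$ by a quasi-polynomial times $e^{-2|\operatorname{Im}\beta_g(w)|}$. This holds for $|\operatorname{Re}w|\le7\Lambda$, $|\operatorname{Im}w|\le\delta$.

Up to negligible errors, we therefore need only those $g$ for which $\operatorname{Im}\beta_g$ is moderate on this rectangle. Call them *good*. The gradient estimate for harmonic functions shows that $\beta_g$ is then slow.

Identify $\mathcal H\otimes\mathcal H$ with the Fock space over two copies of the one-particle space.

**Lemma 7.** *Let $g$ be good, and let $\xi_i=\eta_i\cdot\tau$, with $|\eta_i|/n_0$ moderate. On sectors with $O(n_0)$ magnons,*
$$\Gamma(Qe^{i\xi_1})\,\widetilde M_g\,\Gamma(e^{i\xi_2}Q\oplus e^{i\xi_3}Q)$$
*is, up to a negligible error, a sum of elements of the two classes $\mathcal G(T_\pm)$, where*
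$$T_\pm=Qe^{i\xi_1}\big(\pm P^-e^{i\xi_2}Q,\ P^+e^{i\xi_3}Q\big).$$
*The approximant has quasi-polynomial norm, independently of the chosen accuracy.*

*Proof.* **Commutation relations.** Adding the same string to the output and one input changes $q$ by
$$\tfrac12\omega(u-u_L,\lambda)\quad\text{or}\quad-\tfrac12\omega(u-u_R,\lambda),$$
respectively. These changes cancel the phases in (2). Absorbing parities into $B_1$, the first identity in (8) becomes
$$c(\lambda)\widetilde M_g-\widetilde M_g(c(\lambda)\otimes1)=\big[e^{iq}e^{-i\omega(u-u_L-u_R,\lambda)/2}G(\Xi+\tau(\lambda)-g)\big]\circ B_1(\lambda).\tag{12}$$
The other five identities give the same type of multiplier, with possible sign changes of $\omega$ and $\tau$. In the reflected identities, $c$ is replaced by $\bar c=(-1)^{\mathcal N}c$.

The point of (12) is that the $\lambda$-dependence involves only the difference $u-u_L-u_R$. Since $g$ is good, completing the square shows that the multiplier has quasi-polynomial norm for $|\operatorname{Im}\lambda|\le\delta$. Estimate (11) therefore applies to the right side.

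**Choice of modes.** Let $\Pi_-=1_{-3Y\le y\le-y_0}$ and $\Pi_+=1_{y_0\le y\le3Y}$, with $y_0$ moderate. Let $\mathfrak k^\pm$ be the spectral subspace of $\Pi_\pm\chi_1^2\Pi_\pm$ for eigenvalues at least $1-\varepsilon_1$, with $\varepsilon_1$ negligible. These spaces are orthogonal and have dimension $O(\Lambda Y)$. For their unit vectors, $f-\chi_1f$ is negligible.

For large $y_0$, estimates (11) and (12) show that, up to negligible errors:

- $\widetilde M_g$ intertwines $c(f),c^\dagger(f)$ on the left input and the output, for $f\in\mathfrak k^-$;
- it intertwines $\bar c(f),\bar c^\dagger(f)$ on the right input and the output, for $f\in\mathfrak k^+$;
- it kills creation of a $\mathfrak k^+$ mode on the left input, or of a $\mathfrak k^-$ mode on the right input.

Let $E$ be one of $e^{-i\xi_1}Q$, $e^{i\xi_2}Q$, $e^{i\xi_3}Q$. Then $\chi_1E=E$. Its frequencies beyond $3Y$ are negligible by (11), for large $C_2$. Also $1_{|y|<y_0}\chi_1\equiv0$.

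Lemma 6 gives $(\Pi_\pm-\Pi_\pm\chi_1^2\Pi_\pm)E\equiv0$, with error as small as desired compared with $\varepsilon_1$. Hence
$$P_{\mathfrak k^\pm}E\equiv\Pi_\pm E\equiv P^\pm E.\tag{13}$$
Up to negligible errors, all three ranges thus lie in $\mathfrak k^-\oplus\mathfrak e\oplus\mathfrak k^+$, for some $\mathfrak e$ of moderate dimension. Compress $\widetilde M_g$ to the Fock spaces over this space. They contain at most $n_1$ magnons.

**Averaging.** Project the killed modes onto their vacuum. Then average successively under conjugation by each intertwined Majorana operator, on input and output together. These averages commute and do not increase the norm. There are polynomially many, so the total change is negligible.

The result is an exact intertwiner. It therefore acts as
$$(\psi\wedge e_L)\otimes(e_R\wedge\psi')\longmapsto\psi\wedge V(e_L\otimes e_R)\wedge\psi',$$
where $\psi,\psi'$ lie over $\mathfrak k^-,\mathfrak k^+$, and $V$ maps between Fock spaces over $\mathfrak e$. Expanding $V$ in occupation bases gives elements of $\mathcal G((\pm P_{\mathfrak k^-},P_{\mathfrak k^+}))$. Now use (13) and (G1). ∎

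### 3.4. Proof of the theorem

Up to a normalization constant,
$$M'=\int da\,db\,dg\;\big[e^{-i\tilde q}G(\Sigma_L-a)G(\Sigma_R-b)G(\Xi-g)\big]\circ\widetilde M_g.\tag{14}$$
Expand the quadratic form $\tilde q$ at $(\Sigma,\Sigma_L,\Sigma_R)=(a+b+g,a,b)$. Its linear part gives the one-particle phases
$$\xi_1=\beta_a-\beta_b,\qquad\xi_2=-\beta_{a+g},\qquad\xi_3=\beta_{b+g}.$$
The remaining multiplier is a complex Gaussian in the deviations. Its Fourier transform has moderate width and quasi-polynomial total variation. Up to a negligible tail, it therefore adds only slow phases to the $\xi_i$.

Insert (14) for the four gluing maps in (10). At the two ends, also insert projections $E,E'$ onto unit cubes of $(\Sigma_L,\Sigma_R)$, with all centres in $\operatorname{supp}\chi$. These are product operators, and there are quasi-polynomially many. Choose a configuration $(u_L,u_R)$ in the input cube and $(u_L',u_R')$ in the output cube.

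The Gaussians and the last observation of Section 3.2 allow us to discard all parameters except the following. The two outer pairs $(a,b)$ lie within moderate distance of the corresponding cubes. The two inner pairs lie within moderate distance of each other. All $g$'s are good, and all parameters are at most $n_0$ times a moderate quantity.

The integration domain has moderate dimension and polynomial diameter. The integrand has a quasi-polynomial Lipschitz constant. We may thus replace the integrals by quasi-polynomially many terms.

By Lemma 7, each gluing map contributes classes with
$$T\equiv\big(R^-P_\beta^-e^{-i\beta_b},\ R^+P_\beta^+e^{i\beta_a}\big),\qquad\beta=\beta_a-\beta_b,$$
where $R^\pm$ are regular. In the product of the inner pair, the large phases cancel up to slow ones. That product is a regular contraction, and remains one after conjugation by $e^{i\xi_0}$. Call it $R_*$.

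We have reduced (10) to quasi-polynomially many terms
$$E'XE,\qquad X\in\mathcal G(T),\qquad T=T_{\rm out}^\dagger R_*T_{\rm in}.\tag{15}$$
Let $\beta,\beta'$ be the phases $\beta_a-\beta_b$ evaluated at the two reference configurations. By Lemma 6, replacing the outer parameters by these values does not change the projections modulo $\equiv$.

**Lemma 8.** *A term (15) is negligible unless $\beta-\beta'$ is slow.*

*Proof.* Regard configurations as counting measures, and put
$$\rho=\tfrac12\big((u_L'-u_L)-(u_R'-u_R)\big),\qquad D(\lambda)=-\partial_\lambda\omega(\rho,\lambda).$$
On $I$, $D$ differs from $\partial_\lambda(\beta-\beta')$ by at most one. For $|\lambda|\ge4\Lambda$ we have $|D|\le1$, because derivatives of $\theta$ decay exponentially. Write $\|D_j\|$ for the supremum norm of its type-$j$ component.

Let $\mathsf s(\lambda)=1/(2\gamma\cosh(\pi\lambda/\gamma))$, whose integral is $1/2$. Fix a type $j$ and $\mu\in\mathbb R$. Let $\varphi=\chi_1^2\,\mathsf s(\mu-\cdot)$ on that type, and zero on the others. Define
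$$S_+=P_{\beta'}^-\sqrt\varphi\,P_\beta^+,\qquad S_-=P_{\beta'}^+\sqrt\varphi\,P_\beta^-,\qquad \Pi=S_+^\dagger S_+-S_-^\dagger S_-.$$
Lemma 6 gives $\Pi\equiv\varphi(P_{\beta'}^--P_\beta^-)$. For $\tilde\varphi=\frac12(\varphi\oplus-\varphi)$ it also gives
$$e^{\pm\tilde\varphi}Te^{\mp\tilde\varphi}\equiv T_{\rm out}^\dagger e^{\pm\Pi}R_*T_{\rm in}.$$
The second quantization of the right side has norm at most $\exp\|S_\pm\|_2^2$, where $\|\cdot\|_2$ is the Hilbert–Schmidt norm.

On each cube, $d\Gamma(\tilde\varphi)$ is constant up to a moderate amount, by Chebyshev approximation of $\mathsf s(\mu-\cdot)$. Thus (G2) makes (15) negligible unless
$$\pm\int\varphi\,d\rho\le\|S_\pm\|_2^2+\text{moderate}.\tag{16}$$
The bounds are uniform in $\mu$.

For $g=\sqrt\varphi\,e^{i(\beta-\beta')}$ and the unitary Fourier transform,
$$2\pi\|S_\pm\|_2^2=\int_{\mp y>0}|y|\,|\hat g(y)|^2dy.$$
The difference of these two quantities is $\int\varphi D+O(1)$. Each is at most $\|g\|\|g'\|\le\frac12\|D_j\|+O(1)$. Hence (16) implies
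$$|\mathsf s*2\pi\rho_j|,\quad|\mathsf s*(D_j-2\pi\rho_j)|\ \le\ \tfrac12\|D_j\|+\text{moderate}.\tag{17}$$
These inequalities express the Pauli principle for strings crossing the cut.

We combine them with the scattering kernel [14]. Let $x$ be $\gamma/2$ times the Fourier variable. The transform of $-\partial_\lambda\arg e_k/2\pi$ is $\operatorname{sh}((m-k)x)/\operatorname{sh}(mx)$. Summing over string members, the identity plus $\partial_\lambda\theta/2\pi$ has transform
$$2\coth x\;\frac{\operatorname{sh}(\min(n,l)x)\,\operatorname{sh}((m-\max(n,l))x)}{\operatorname{sh}(mx)},\qquad1\le n,l\le m-1.$$
This matrix is the inverse of $1-\mathcal I/(2\cosh x)$, where $\mathcal I$ is the adjacency matrix of the path $1,\dots,m-1$. The transform of $\mathsf s$ is $1/(2\cosh x)$.

Using $K_\circ(\lambda)=K_{m-1}(-\lambda)^{-1}$, we obtain $D_\circ(\lambda)=D_{m-1}(-\lambda)$ and
$$D_n=\mathsf s*(h_{n-1}+h_{n+1}),\qquad h_0=h_m=0.$$
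Here $h_n=D_n-2\pi\rho_n$ for $n\le m-2$, and $h_{m-1}=D_{m-1}-2\pi\rho_{m-1}+2\pi\rho_\circ(-\cdot)$. Set $D_0=0$. Up to moderate additive terms, (17) yields
$$\|D_n\|\le\tfrac12(\|D_{n-1}\|+\|D_{n+1}\|)\quad(1\le n\le m-3),$$
$$\|D_{m-2}\|\le\tfrac12\|D_{m-3}\|+\|D_{m-1}\|,\qquad\|D_{m-1}\|\le\tfrac12\|D_{m-2}\|.$$
The last two inequalities give $\|D_{m-2}\|\le\|D_{m-3}\|+\text{moderate}$. The first gives convexity up to moderate terms, starting from $D_0=0$. All $\|D_n\|$ are therefore moderate. ∎

For the remaining terms, $\chi_1P_{\beta'}^\pm P_\beta^\mp\equiv0$ by Lemma 6(a). Regular operators commute with these projections, so both off-diagonal blocks of $T$ are $\equiv0$. By (G1), we can replace $T$ by its block-diagonal part.

Its second quantization is a product operator on $\mathcal H\otimes\mathcal H$. Each additional fermion operator has Schmidt rank at most two, since
$$c^\dagger(f_L\oplus f_R)=c^\dagger(f_L)\otimes1+(-1)^{\mathcal N}\otimes c^\dagger(f_R).$$
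Thus every term, and their sum, has quasi-polynomial Schmidt rank. Compressing each factor to its physical half-window approximates $O(t)$ within $O(\varepsilon)$. Rescaling $\varepsilon$ proves the theorem. ∎

## 4. Applications

Use the normalized Hilbert–Schmidt norm, which is bounded by the operator norm. Let $p_1\ge p_2\ge\dots$ be the normalized squared Schmidt coefficients of $O(t)\neq0$ across a bond. The operator entanglement is $S=-\sum_kp_k\log p_k$.

**Corollary 1.** *At the anisotropies of the theorem, $S(O(t))\le C_O\log^C(2+|t|)$, uniformly in the bond.*

*Proof.* The theorem gives
$$\sum_{\log k>s}p_k\le C_O(2+|t|)^2\exp(-cs^{1/C}).$$
Integrating this tail bounds $\sum_kp_k\log k$ polylogarithmically. Comparison with the distribution $6/(\pi k)^2$ gives $S\le2\sum_kp_k\log k+\log(\pi^2/6)$. ∎

The approximations can also be found without using the Bethe ansatz. We apply the soft thresholding of tensor networks studied by Bachmayr and Schneider [26].

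**Corollary 2.** *A matrix product operator within $\varepsilon$ of $O(t)$ in normalized Hilbert–Schmidt norm can be computed with $\exp(C\ell^C)$ arithmetic operations and singular value decompositions of matrices of that size. The same cost suffices for infinite-temperature correlations of $O(t)$ with a local operator of norm one, to accuracy $\varepsilon$.*

*Proof.* Use a Lieb–Robinson window of $n$ sites and $p$ Trotter steps, with $p$ polynomial and total Trotter error at most $\varepsilon$. Put $\varepsilon'=\varepsilon/(np)$, and choose the window so that its error is at most $\varepsilon'$. Let $\mathcal R$ be the theorem's rank bound at accuracy $\varepsilon'$.

After every step, visit all bonds and replace each Schmidt coefficient $s$ by $(s-s_0)_+$, where $s_0=\varepsilon'/\sqrt{\mathcal R}$. This operation is the proximal map of the nuclear norm, so it is nonexpansive. It changes the exact evolved operator by $O(\varepsilon')$. The errors therefore add, to a total of $O(\varepsilon)$.

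At each bond, the number of coefficients exceeding $s_0$ is at most $\mathcal R+(C\varepsilon/s_0)^2$, which is quasi-polynomial. Thresholding at one bond can be implemented by a linear map on either side of it, so it does not increase ranks at other bonds. One Trotter step increases each rank by at most a constant factor. ∎

## 5. Conclusion

Local operators in the XXZ chain at $\Delta=\pm\cos(\pi/m)$ have quasi-polynomial approximate Schmidt rank and polylogarithmic operator entanglement. The root of unity supplies finitely many string types, each with a unitary carrier. These carriers make the map to free fermions local enough to control the whole evolved operator.

Two questions are not settled here. The first is whether the power of the logarithm can be reduced to the conjectured value one. The second is whether the bound holds at other anisotropies, which require different fusion relations or infinitely many string types.
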